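\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Ga}{\mathbb G}
\newcommand{\Ha}{\mathbb H}
\newcommand{\Ua}{\mathbb U}
\newcommand{\Ta}{\mathbb T}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\Alg}{\mathcal A}
\newcommand{\Sect}{\mathcal S}
\newcommand{\Fund}{\mathcal F}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step \textnormal{#1.} #2} \ignorespaces}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
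\newtheorem{eg}[thm]{Example}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Superrigidity in positive characteristic]
{Superrigidity for all representations of \\ $S$-arithmetic groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Ga$ be a simply connected, absolutely almost simple group over a global field~$K$ of characteristic $p>0$, and let $\Gamma$ be an $S$-arithmetic subgroup, where the $S$-rank of~$\Ga$ is at least two. We prove that every finite-dimensional representation of~$\Gamma$ in characteristic~$p$ is the product of a representation with finite image and a commuting representation of $\Ga(K)$ whose entries are polynomials in field embeddings and Hasse derivatives. The superrigidity theorem of Margulis and Venkataramana describes a representation only modulo the unipotent radical of its Zariski closure, and in characteristic~$p$ this radical is often nontrivial.

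As applications, we compute the first cohomology groups that replace Margulis's vanishing theorem, and we prove superrigidity for many $S$-arithmetic groups that have a radical.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be an $S$-arithmetic subgroup of a simple algebraic group of higher $S$-rank over a global field~$K$. If $K$ is a number field, the Margulis Superrigidity Theorem \cite[Ch.~VIII]{Ma} describes \emph{every} finite-dimensional representation of~$\Gamma$. Witte~\cite{Wi} proved an archimedean superrigidity theorem for solvable $S$-arithmetic groups, and combined it with Margulis's theorem to treat groups with a radical. (See~\cite{MS} for nonarchimedean representations of the solvable groups.) If $K$ is a function field, then even for simple groups the known theorem has a hypothesis on the Zariski closure of the image (see~\ref{MV}). We remove this hypothesis, and determine all the representations up to a finite error (see~\ref{main}).

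\begin{assump} \label{assump}
Throughout the paper,
\begin{itemize}
\item $K$ is a global field of characteristic $p>0$;
\item $\Ga$ is a connected, simply connected, absolutely almost simple $K$-group, realized in some $\SL_N$;
\item $S$ is a set of places of~$K$, possibly infinite, with $\sum_{v\in S}\rank_{K_v}\Ga\ge2$;
\item $\Gamma$ is a subgroup of $\Ga(K)$ commensurable with $\Ga(\OO(S))$, where $\OO(S)$ is the ring of $S$-integers; and
\item $\Omega$ is an algebraically closed field of characteristic~$p$.
\end{itemize}
When $S$ is finite, $G$ denotes the product of the groups $G_v=\Ga(K_v)$ over those $v\in S$ at which $\Ga$ is isotropic. Then $\Gamma$ is a lattice in~$G$.
\end{assump}

Representations of~$\Gamma$ in characteristic other than~$p$ have finite image \cite[Ch.~VIII]{Ma}. In characteristic~$p$, the basic result is the following. (Bader and Furman~\cite{BF} extended it to complete valued fields~$k$, with the same hypothesis on~$\Ha$.)

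\begin{thm}[{Margulis \cite[Thm.~VII.5.6]{Ma}, Venkataramana \cite{Ve}}] \label{MV}
Assume $S$ is finite. Let\/ $\Ha$ be a connected, adjoint, absolutely simple group over a local field~$k$ of characteristic~$p$. Every homomorphism\/ $\Gamma\to\Ha(k)$ with unbounded, Zariski dense image extends to a continuous homomorphism $G\to\Ha(k)$. \qed
\end{thm}

In characteristic zero, Margulis passes from such a statement to arbitrary representations by proving that the Zariski closure of the image is always semisimple. Here that is false.

\begin{eg}[{cf.~\cite[8.18]{BT}}]
Let $\Gamma=\SL_3(\Fp[t])$. Then
$$\gamma\mapsto\begin{pmatrix}\gamma& d\gamma/dt\\0&\gamma\end{pmatrix}$$
is a representation whose image has Zariski closure $\SL_3\ltimes\mathfrak{sl}_3$ (see~\ref{dense}). Longer Taylor expansions give unipotent radicals of arbitrarily large nilpotency class.
\end{eg}

Our main theorem says that differentiation is the only new phenomenon.

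\begin{defn} \label{std}
Fix $t\in K\smallsetminus K^p$. There is a unique ring homomorphism $K\to K[[\epsilon]]$ that is the identity modulo~$\epsilon$ and sends $t$ to $t+\epsilon$. Write it as $x\mapsto\sum_j D_j(x)\epsilon^j$. The maps~$D_j$ are the \emph{Hasse derivatives}.

Let $X$ be an affine $K$-variety. A function $X(K)\to\Omega$ is a \emph{differential polynomial} if it belongs to the $\Omega$-algebra generated by the functions $\tau\circ D_j\circ\phi$, where $\phi\in K[X]$, $j\ge0$, and $\tau\colon K\to\Omega$ is a field embedding. If $\Ha$ is a linear algebraic $K$-group, a homomorphism $\Ha(K)\to\GL_n(\Omega)$ is \emph{standard} if its entries are differential polynomials.
\end{defn}

Every standard representation of $\Ga(K)$ is a composite
$$\Ga(K)\longrightarrow\Ga(B)\longrightarrow\GL_n(\Omega),\qquad B=\bigl(\Omega[\epsilon]/(\epsilon^q)\bigr)^r,$$
where the first map is induced by a ring homomorphism $K\to B$, and the second is a morphism of algebraic groups over~$\Omega$ (see \ref{taylor} and~\ref{dense}).

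\begin{mainthm}[see \S\ref{main-sect}] \label{main}
Let $\alpha\colon\Gamma\to\GL_n(\Omega)$ be any homomorphism. Then there are a standard representation $\sigma\colon\Ga(K)\to\GL_n(\Omega)$ and a homomorphism $\nu\colon\Gamma\to\GL_n(\Omega)$, such that $\nu(\Gamma)$ is finite, $\nu(\Gamma)$ commutes with $\sigma(\Ga(K))$, and
$$\alpha(\gamma)=\sigma(\gamma)\,\nu(\gamma)\qquad\text{for all }\gamma\in\Gamma.$$
The pair $(\sigma,\nu)$ is unique, and the image of~$\sigma$ lies in the Zariski closure of~$\alpha(\Gamma)$.
\end{mainthm}

There is no restriction on~$p$, on the type of~$\Ga$, or on the $K$-rank of~$\Ga$. In particular, cocompact lattices are included. So is the group $\Ga(K)$ itself, even if $\Ga$ is anisotropic.

The main step is a superrigidity theorem over local fields. For its counterpart in characteristic zero, see \cite[Ch.~VII]{Ma} and~\cite{FM}.

\begin{thm}[see \S\ref{local-sect}] \label{local}
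Assume $S$ is finite. Let $k$ be a local field of characteristic~$p$, and let $\alpha\colon\Gamma\to\GL_n(k)$ be any homomorphism. Then there are a continuous homomorphism $\pi\colon G\to\GL_n(k)$ and a homomorphism $c\colon\Gamma\to\GL_n(k)$, such that
\begin{itemize}
\item $\alpha(\gamma)=\pi(\gamma)\,c(\gamma)$ for all $\gamma\in\Gamma$;
\item $c(\Gamma)$ is bounded and commutes with $\pi(G)$; and
\item every matrix that commutes with $\alpha(\Gamma)$ commutes with $\pi(G)$.
\end{itemize}
\end{thm}

The following corollaries are proved in \S\ref{appl-sect}. Over number fields, Margulis showed that $H^1(\Gamma,V)=0$ for every finite-dimensional module~$V$ of characteristic zero. The first corollary says what takes the place of this. Its hypothesis on~$\mathfrak g$ holds, for example, if $p>3$ and $\Ga$ is not of type $A_{lp-1}$ for any~$l$.

\begin{cor} \label{cohom}
Fix an inclusion $K\subset\Omega$, and assume the Lie algebra~$\mathfrak g$ of\/~$\Ga_\Omega$ is an irreducible $\Ga_\Omega$-module. Let $V$ be a nontrivial, irreducible, rational\/ $\Ga_\Omega$-module.
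\begin{enumerate}
\item If $V$ is $\mathfrak g$ or a Frobenius twist of~$\mathfrak g$, then $\dim_\Omega H^1(\Gamma,V)=1$.
\item Otherwise, restriction from rational cohomology is an isomorphism $H^1(\Ga_\Omega,V)\to H^1(\Gamma,V)$.
\end{enumerate}
\end{cor}

Thus, every infinitesimal deformation of~$\Gamma$ in~$\Ga_\Omega$ is equivalent to a multiple of the one given by $d/dt$. The second assertion of the next corollary is predicted by Serre's conjecture that the congruence kernel is finite. We do not use any case of that conjecture.

\begin{cor} \label{adelic}
Let $k$ be a local field of characteristic~$p$.
\begin{enumerate}
\item Every homomorphism\/ $\Gamma\to\GL_n(k)$ agrees on a finite-index subgroup with a continuous homomorphism $\prod_{v\in T}\Ga(K_v)\to\GL_n(k')$, for some finite set~$T$ of places and some finite extension $k'$ of~$k$.
\item If $S$ is finite and\/ $\Ga$ is isotropic at every $v\in S$, then the congruence kernel has finite image under every continuous homomorphism from the profinite completion~$\widehat\Gamma$ to $\GL_n(k)$.
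\end{enumerate}
\end{cor}

Finally, as in~\cite{Wi}, one can allow a radical. The next corollary applies to $\SL_3(\Fp[t])\ltimes\Fp[t]^3$, for instance, and to the semidirect product of a symplectic group and a Heisenberg group when $p$ is odd.

\begin{cor} \label{radical}
Assume $S$ is finite. Let\/ $\Ha=\Ga\ltimes\Ua$, where the unipotent $K$-group~$\Ua$ has a $\Ga$-invariant central series\/ $\Ua=\Ua^1\supset\dots\supset\Ua^{d+1}=e$ over~$K$, such that
\begin{itemize}
\item each $V_i=\Ua^i/\Ua^{i+1}$ is a vector group on which\/ $\Ga$ acts linearly;
\item each commutator map $V_1\times V_i\to V_{i+1}$ is bilinear, and its image spans~$V_{i+1}$; and
\item $V_1$ is a direct sum of nontrivial, absolutely irreducible modules.
\end{itemize}
Then every homomorphism from an $S$-arithmetic subgroup of\/~$\Ha$ to $\GL_n(\Omega)$ agrees on a finite-index subgroup with a standard representation of\/~$\Ha(K)$.
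\end{cor}

\begin{rem}
Standard representations have the form that Borel and Tits conjectured for abstract homomorphisms of isotropic groups over fields \cite[8.19]{BT}. In characteristic~$p$, such descriptions were obtained for Chevalley groups by Seitz~\cite{Se} over perfect fields, and by Boyarchenko and I.~Rapinchuk~\cite{BR} over semilocal rings. Those arguments depend on root subgroups, which an anisotropic group does not have.

The proof of Thm.~\ref{local} begins as Margulis's proof does, with Lyapunov subspaces and finite-dimensional spaces of measurable sections \cite[Chs.~V and~VII]{Ma}. The new point is that the $G$-finite sections of the endomorphism bundle form an algebra on which $G$ acts by \emph{inner} automorphisms, although this algebra need not be semisimple. This serves as a substitute for complete reducibility.
\end{rem}

\section{The case of a local field} \label{local-sect}

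In this section, $S$ is finite and $k$ is a local field of characteristic~$p$. We prove Thm.~\ref{local}, using the known properties of $G$ and~$\Gamma$ that are listed in \S\ref{arith-sect}.

For each factor~$G_v$, choose a maximal $K_v$-split torus and a uniformizer. Evaluating the cocharacters of these tori at the uniformizers gives a discrete, free abelian subgroup~$A$ of~$G$, of rank at least two. Fix $a\in A$ on which no relative root is trivial, and let
$$U^\pm=\{\,u\in G\mid a^{-m}ua^m\to e\text{ as }m\to\pm\infty\,\}.$$
These are the unipotent radicals of opposite minimal parabolic subgroups, so they generate~$G$.

Let $\Fund$ be a fundamental domain as in Thm.~\ref{lattice}(4), and define $\gamma(g)\in\Gamma$ by $g\in\Fund\,\gamma(g)$.

\begin{defn} \label{lyap}
For $\alpha\colon\Gamma\to\GL_n(k)$, $g\in G$, and $\lambda\in\mathbb R$, let
$$E_\lambda(g)=\{0\}\cup\Bigl\{\,w\in k^n\Bigm|\lim_{m\to\pm\infty}\frac1m\log\bigl|\alpha\bigl(\gamma(a^mg)\bigr)w\bigr|=\lambda\,\Bigr\}.$$
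By Thm.~\ref{lattice}(3,4), the Multiplicative Ergodic Theorem over local fields (\cite{Ra}, \cite[Thm.~V.2.1]{Ma}) applies. It gives a finite set of numbers~$\lambda$, the \emph{exponents} of~$\alpha$, such that $k^n$ is the direct sum of the corresponding subspaces $E_\lambda(g)\ne0$, for a.e.~$g$. The associated \emph{Lyapunov projections} $P_\lambda(g)\in\Mat_n(k)$ depend measurably on~$g$, and satisfy
$$P_\lambda(ag)=P_\lambda(g),\qquad P_\lambda(g\gamma)=\alpha(\gamma)^{-1}P_\lambda(g)\,\alpha(\gamma).$$
\end{defn}

\begin{lem} \label{weights}
Let $W$ be a finite-dimensional continuous $G$-module over~$k$. Write $W=\bigoplus_\mu W_\mu$, where $W_\mu$ is $a$-invariant and the eigenvalues of~$a$ on~$W_\mu$ have absolute value~$e^\mu$.
\begin{enumerate}
\item If $u\in U^+$, then $(u-1)W_\mu\subset\bigoplus_{\mu'>\mu}W_{\mu'}$. The same holds for~$U^-$, with the inequality reversed.
\item If\/ $0$ is the only exponent of the $\Gamma$-module~$W$, then $G$ acts trivially.
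\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $a^{-m}(u-1)a^m\to0$ in $\End(W)$ as $m\to+\infty$. So $u-1$ lies in the part of $\End(W)$ on which conjugation by~$a$ has eigenvalues of absolute value greater than~$1$.

(2) Write $a^mg=x_m\,\gamma(a^mg)$. For a.e.~$g$, Poincar\'e recurrence shows that $x_m$ stays in a compact set along some sequence $m\to+\infty$ and along some sequence $m\to-\infty$. Along both sequences, the norm of~$a^m$ on~$W$ is $e^{o(m)}$. Hence $W=W_0$, so $U^+$ and~$U^-$ act trivially by~(1).
\end{proof}

\begin{proof}[Proof of Thm.~\ref{local}]
Let $\Sect$ be the $k$-algebra of measurable maps $s\colon G\to\Mat_n(k)$, modulo equality~a.e., such that
$$s(g\gamma)=\alpha(\gamma)^{-1}s(g)\,\alpha(\gamma)\qquad(\gamma\in\Gamma).$$
The group~$G$ acts on~$\Sect$ by algebra automorphisms: $(h\cdot s)(g)=s(h^{-1}g)$. Let $\Alg$ be the subalgebra consisting of all~$s$ whose $G$-orbit spans a finite-dimensional space.

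\step{1}{Every $a$-invariant element of~$\Sect$ belongs to~$\Alg$. In particular, $P_\lambda\in\Alg$.}
Let $e\ne b\in A$, and let $W$ be a finite-dimensional, $b$-invariant subspace of~$\Sect$. Suppose $T_1,\dots,T_l\colon W\to\Sect$ are linearly independent, $b$-equivariant linear maps. Evaluation at~$g$ gives maps $T_i(g)\colon W\to\Mat_n(k)$, defined for a.e.~$g$. The space of linear relations among them is unchanged when $g$ is replaced by $bg$ or~$g\gamma$. By ergodicity it is essentially constant, and therefore zero. So $l\le n^2\dim W$. Each element of the centralizer $C_G(b)$ defines a $b$-equivariant map $W\to\Sect$. We conclude that the span of $C_G(b)\cdot W$ is finite-dimensional. This span is $A$-invariant, so the argument can be repeated with any other nontrivial element of~$A$.

It remains to note that $G$ is a product of finitely many such centralizers. Since $A$ has rank at least two, each relative root group is centralized by a nontrivial element of~$A$. So the open dense set $U^-C_G(A)U^+$ lies in a finite product of centralizers, and $G$ is the product of this set and its inverse.

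\step{2}{The action of~$G$ on each finite-dimensional invariant subspace~$W$ of~$\Alg$ is continuous, and each $s\in W$ has a continuous representative.}
Translation is continuous for the topology of local convergence in measure. This is a Hausdorff vector space topology, so it induces the usual topology on~$W$. The measurable map $G\to\Hom(W,\Mat_n(k))$ that sends $g$ to $s\mapsto(g\cdot s)(g)$ is essentially invariant under each left translation, so it is essentially equal to a constant~$T$. Then $s(g)=T(g^{-1}\cdot s)$ a.e., and the right side is continuous.

\medskip
We may now write $\Alg=\bigoplus_\mu\Alg_\mu$, as in Lem.~\ref{weights}. The next step compares this grading with the one defined by the idempotents~$P_\lambda$.

\step{3}{We have $\Alg_\mu=\bigoplus_{\lambda-\lambda'=\mu}P_\lambda\Alg P_{\lambda'}$.}
The projections $s\mapsto P_\lambda sP_{\lambda'}$ commute with~$a$, and their sum is the identity. So it suffices to show that $\mu=\lambda-\lambda'$ whenever there is a nonzero $s\in\Alg_\mu\cap P_\lambda\Alg P_{\lambda'}$.

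Fix a norm on the span~$W$ of $G\cdot s$, and write $|w|_h=|\alpha(\gamma(h))w|$ for $w\in k^n$ and $h\in G$. There is a finite measurable function~$C$ on $G/\Gamma$ such that
$$|s'(h)w|_h\le C(h)\,\|s'\|\,|w|_h\qquad(s'\in W,\ w\in k^n).$$
For $g$ in a set of positive measure, there is some $w\in E_{\lambda'}(g)$ with $0\ne s(g)w\in E_\lambda(g)$. Take $h=a^mg$ and $s'=a^m\cdot s$, so $s'(h)=s(g)$. Taking logarithms gives
$$m\lambda\le\log C(a^mg)+m\mu+m\lambda'+o(m).$$
For a.e.~$g$, recurrence shows that $C(a^mg)$ is bounded along a sequence $m\to+\infty$ and along a sequence $m\to-\infty$. Hence $\lambda=\mu+\lambda'$.

\step{4}{Every element of~$G$ acts on~$\Alg$ by an inner automorphism.}
It suffices to treat $u\in U^+$, since the case of~$U^-$ is symmetric. Write $\Alg_{>\mu}=\bigoplus_{\mu'>\mu}\Alg_{\mu'}$. By Step~3, the grading is compatible with multiplication and has only finitely many nonzero terms, so $1+\Alg_{>0}$ is a group. By Lem.~\ref{weights}(1), this group contains
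$$\theta=\sum_\lambda(u\cdot P_\lambda)\,P_\lambda.$$
Both $\{P_\lambda\}$ and $\{u\cdot P_\lambda\}$ are systems of orthogonal idempotents, so $\theta P_\lambda=(u\cdot P_\lambda)\theta$. Thus, the automorphism
$$\phi(s)=\theta^{-1}(u\cdot s)\,\theta$$
fixes each~$P_\lambda$. By Step~3, it preserves each~$\Alg_\mu$. On the other hand, Lem.~\ref{weights}(1) shows that $\phi(s)-s\in\Alg_{>\mu}$ for $s\in\Alg_\mu$. So $\phi$ is the identity, as desired.

\step{5}{Construction of $\pi$ and~$c$.}
By Step~2, evaluation at~$e$ is an algebra homomorphism $\Alg\to\Mat_n(k)$. Its kernel is a two-sided ideal, so it is $G$-invariant by Step~4. Hence the kernel is zero. We identify $\Alg$ with its image. Then $s(g)=g^{-1}\cdot s$, and
$$\gamma\cdot s=\alpha(\gamma)\,s\,\alpha(\gamma)^{-1}\qquad(\gamma\in\Gamma,\ s\in\Alg).$$
Since $\Alg$ is finite-dimensional, Lem.~\ref{lift} gives a continuous homomorphism $\pi\colon G\to\Alg^\times$ with $g\cdot s=\pi(g)s\pi(g)^{-1}$. Then $c(\gamma)=\pi(\gamma)^{-1}\alpha(\gamma)$ centralizes~$\Alg$. In particular, it commutes with $\pi(G)$, and it follows that $c$ is a homomorphism. A matrix that commutes with $\alpha(\Gamma)$ is a constant element of~$\Sect$. It is fixed by~$G$, so it commutes with $\pi(G)$.

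\step{6}{The only exponent of~$c$ is~$0$.}
Let $Q_\lambda$ be a Lyapunov projection of~$c$. Because $\pi(G)$ commutes with $c(\Gamma)$, it preserves the Lyapunov subspaces of~$c$, so it commutes with $Q_\lambda(g)$. Therefore
$$Q_\lambda(g\gamma)=c(\gamma)^{-1}Q_\lambda(g)\,c(\gamma)=\alpha(\gamma)^{-1}Q_\lambda(g)\,\alpha(\gamma).$$
So $Q_\lambda\in\Alg$, by Step~1. Then $Q_\lambda(e)=\pi(g)Q_\lambda(g)\pi(g)^{-1}=Q_\lambda(g)$, so $Q_\lambda$ is constant. Its image is thus a subrepresentation~$c_\lambda$ of~$c$, and
$$\log\bigl\|c_\lambda\bigl(\gamma(a^mg)\bigr)\bigr\|=m\lambda+o(m)\qquad(m\to\pm\infty).$$
Since $\Gamma$ has finite abelianization, we have $|\det c_\lambda|=1$, so the left side is nonnegative. Hence $\lambda=0$.

\step{7}{The image of~$c$ is bounded.}
Suppose not. Choose a finite-index subgroup~$\Gamma_0$ of~$\Gamma$ such that $c(\Gamma_0)$ has connected Zariski closure. After a finite extension of~$k$, we may assume $c|_{\Gamma_0}$ is block triangular, with absolutely irreducible diagonal blocks. Some block is unbounded. (Otherwise, we could take the blocks to be integral, and conjugate by a block-scalar matrix to make a finite symmetric generating set of $c(\Gamma_0)$ integral.)

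The Zariski closure of this block is connected and irreducible, hence reductive. It is semisimple, because $\Gamma_0$ has finite abelianization. After another finite extension of~$k$, it has an isogeny onto a product of adjoint, absolutely simple $k$-groups. An isogeny is proper on $k$-points, so the homomorphism~$\delta$ from~$\Gamma_0$ to one of these factors is unbounded. By Thm.~\ref{MV}, $\delta$ extends continuously to~$G$. Realize the factor as a matrix group. On~$\Gamma_0$, the entries of~$\delta$ are polynomials in those of~$c$. So there is a constant~$C_0$ with $\|\delta(\gamma)\|\le C_0\|c(\gamma)\|^{C_0}$ for all $\gamma\in\Gamma$. By Step~6, the only exponent of~$\delta|_\Gamma$ is~$0$. Then $\delta$ is trivial by Lem.~\ref{weights}(2), which is a contradiction.
\end{proof}

\section{Proof of the Main Theorem} \label{main-sect}

We first apply Thm.~\ref{local} repeatedly, over different local fields, to extend a representation to $\Ga(K)$ (see~\ref{extend}). Having done so, we are free to replace~$S$ by a set of places at which $\Ga$ splits. There, root subgroups show that the extension is standard (see~\ref{split}).

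\begin{prop} \label{extend}
Assume $S$ is finite. Let $L$ be a field of characteristic~$p$, and let $\alpha\colon\Gamma\to\GL_n(L)$ be a homomorphism. Then there are an extension field~$L'$ of~$L$, places $v_1,\dots,v_l\in S$ \textnormal{(}not necessarily distinct\/\textnormal{)}, and homomorphisms
$$\pi_i\colon\Ga(K_{v_i})\to\GL_n(L'),\qquad\nu\colon\Gamma\to\GL_n(L'),$$
such that $\nu(\Gamma)$ is finite and $\alpha=\pi_1\cdots\pi_l\,\nu$ on~$\Gamma$. The images of $\pi_1,\dots,\pi_l,\nu$ commute with each other, and with every matrix that commutes with~$\alpha(\Gamma)$.
\end{prop}

\begin{proof}
Let $Z(\alpha)$ be the algebra of matrices that commute with $\alpha(\Gamma)$. Its formation commutes with field extension. We argue by downward induction on its dimension, for all fields at once.

We may assume $\alpha(\Gamma)$ is infinite. We may also assume $L$ is finitely generated, because $\Gamma$ is finitely generated and any two extensions of a field embed in a common one. A finitely generated linear torsion group is finite, so $\alpha(\Gamma)$ has an element of infinite order. Unipotent matrices have finite order, so some eigenvalue of this element is not a root of unity. Adjoin this eigenvalue to~$L$. By \cite[Lem.~4.1]{Ti}, we can embed $L$ in a local field~$k$ in which its absolute value is not~$1$.

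Write $\alpha=\pi c$ as in Thm.~\ref{local}. Since $\alpha(\Gamma)$ is unbounded, $\pi$ is nontrivial. Since $G$ is perfect, $\pi(G)$ is not abelian. But $Z(\alpha)$ commutes with $\pi(G)$, so $\pi(G)\not\subset Z(\alpha)$. The algebra $Z(c)$ contains both $Z(\alpha)$ and~$\pi(G)$, so it is strictly larger than~$Z(\alpha)$. Apply the induction hypothesis to~$c$, and adjoin to the resulting list the restrictions of~$\pi$ to the factors of~$G$.
\end{proof}

The next lemma is known in rank at least two, apart from some cases with $p\le3$ \cite[Thm.~1.2]{BR}. We give a short proof that covers all cases. For the treatment of multiplicative polynomial maps, cf.~\cite{DTV}. Note that Defn.~\ref{std} also makes sense over~$K_v$ (see \S\ref{diff-sect}).

\begin{lem} \label{split}
Suppose\/ $\Ga$ splits over $F=K_v$. Then every homomorphism $\psi\colon\Ga(F)\to\GL_n(\Omega)$ becomes standard after\/ $\Omega$ is enlarged.
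\end{lem}

\begin{proof}
For a root~$\beta$, let $y(x)=\psi(x_\beta(x))$ and $h(r)=\psi(\beta^\vee(r))$, where $x_\beta$ parametrizes the root group. Then $h(r)y(x)h(r)^{-1}=y(r^2x)$. We first show that the entries of~$y$ are differential polynomials.

Say that a map of abelian groups has \emph{finite degree} if, for some~$d$, all of its $(d+1)$-fold differences vanish. Composites of such maps have finite degree. The map~$y$ has finite degree, because $y(F)$ is a commutative group of unipotent matrices. Let $q\ge n$ be a power of~$p$. The matrices $h(r^q)$ are semisimple and commute, so we may assume they are diagonal. Fix $b\in F$, and let $\phi(s)$ be an entry of $y(s^{2q}b)$. Then $\phi$ has finite degree, and there is a character~$\chi$ of~$F^\times$ with $\phi(rs)=\chi(r)\phi(s)$.

Suppose $\phi$ is not constant, and let $d\ge1$ be its degree. Its $d$-fold difference is a nonzero multi-additive map $F^d\to\Omega$. View this as an $\Omega$-linear functional on the ring $\Omega\otimes F\otimes\dots\otimes F$, with tensor products over~$\Fp$. It vanishes on the ideal generated by the elements $(1\otimes r\otimes\dots\otimes r)-\chi(r)$, so this ideal lies in a maximal ideal. Enlarging $\Omega$ to contain the residue field, we obtain embeddings $\tau_i\colon F\to\Omega$ with $\chi(r)=\tau_1(r)\cdots\tau_d(r)$. Now $\phi-\phi(1)\,\tau_1\cdots\tau_d$ has finite degree and vanishes on~$F^\times$. Taking differences at~$0$ along sufficiently many $\Fp$-independent elements shows that it also vanishes at~$0$.

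Thus, the entries of $y(s^{2q}b)$ are polynomials in finitely many embeddings $\tau(s)$. Let $q'=2q$ if $p=2$, and $q'=q$ otherwise. The same conclusion holds for $y(s^{q'}b)$, because, for odd~$p$, we have $s=\bigl(\frac{s+1}2\bigr)^2-\bigl(\frac{s-1}2\bigr)^2$. Write $x=\sum_{i<q'}x_i^{q'}t^i$, so $y(x)=\prod_iy(x_i^{q'}t^i)$. Each function $x\mapsto\tau(x_i)$ is a differential polynomial, by Lem.~\ref{semilinear} for the embedding $\tau^{1/q'}$. So the entries of~$y$ are differential polynomials.

Let $X$ be the big cell of~$\Ga_F$. Since $\Ga$ is simply connected, its split maximal torus is the direct product of the images of the simple coroots. The usual formula for $\beta^\vee(r)$ therefore writes the general point of~$X$ as a fixed word in root elements, whose arguments are regular functions on~$X$. Hence there are a Taylor map $f\colon F\to B$ (see~\ref{taylor}) and a morphism $\sigma_0\colon X(B)\to\Mat_n(\Omega)$, with $\psi=\sigma_0\circ f$ on $X(F)=f^{-1}(X(B))$. By Lem.~\ref{ring-dense}, $f(X(F))$ is dense in the open subset $X(B)$ of~$\Ga(B)$. So the translates $f(g)X(B)$, for $g\in\Ga(F)$, cover~$\Ga(B)$. The morphisms $z\mapsto\psi(g)\,\sigma_0(f(g)^{-1}z)$ on these translates agree with~$\psi$ on the dense subgroup $f(\Ga(F))$. So they glue to a morphism on~$\Ga(B)$, which means $\psi$ is standard.
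\end{proof}

\begin{lem} \label{commens}
Let\/ $\Gamma_0$ be an infinite $S_0$-arithmetic subgroup of\/~$\Ga(K)$, with $S_0$ finite, and let $\Lambda$ be a group with\/ $\Gamma_0\subset\Lambda\subset\Ga(K)$. If a homomorphism $\alpha\colon\Lambda\to\GL_n(\Omega)$ agrees on\/~$\Gamma_0$ with a standard representation~$\sigma$, then $\nu(\lambda)=\sigma(\lambda)^{-1}\alpha(\lambda)$ defines a homomorphism on~$\Lambda$ whose image commutes with $\sigma(\Ga(K))$.
\end{lem}

\begin{proof}
If $\gamma\in\Gamma_0\cap\lambda^{-1}\Gamma_0\lambda$, then $\alpha$ and~$\sigma$ agree on $\gamma$ and on~$\lambda\gamma\lambda^{-1}$, so $\nu(\lambda)$ commutes with~$\sigma(\gamma)$. These elements~$\gamma$ form a finite-index subgroup of~$\Gamma_0$. By Lem.~\ref{dense}, $\nu(\lambda)$ commutes with all of $\sigma(\Ga(K))$. This implies that $\nu$ is a homomorphism.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main}]
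In the first three steps, we assume $S$ is finite.

\step{1}{If\/ $\Ga$ splits at every $v\in S$, then $\alpha$ agrees on a finite-index subgroup with a standard representation over an algebraically closed extension of\/~$\Omega$.}
In Prop.~\ref{extend}, each $\pi_i$ is standard over a suitable extension, by Lem.~\ref{split}. So the restriction of $\pi_1\cdots\pi_l$ to $\Ga(K)$ is a standard representation. It agrees with~$\alpha$ on $\ker\nu$.

\step{2}{The same conclusion holds without the splitting hypothesis.}
By Prop.~\ref{extend}, $\alpha$ agrees on a finite-index subgroup with a representation~$\psi$ of $\Ga(K)$ over an extension of~$\Omega$. By the Chebotarev Density Theorem, there is a set~$S'$ of two places at which $\Ga$ splits. Step~1, for~$S'$, gives a standard representation~$\sigma$ that agrees with~$\psi$ on a finite-index subgroup of $\Ga(\OO(S'))$. By Lem.~\ref{commens}, the set on which $\psi$ and~$\sigma$ agree is a normal subgroup of~$\Ga(K)$. Its intersection with $\Ga(\OO(S\cup S'))$ is infinite, so has finite index in that group (see~\ref{NST}). Hence $\alpha$ agrees with~$\sigma$ on a finite-index subgroup~$\Gamma_1$ of~$\Gamma$.

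\step{3}{The representation~$\sigma$ is standard over\/~$\Omega$ itself.}
Say $\sigma$ is standard over $\Omega'\supset\Omega$, and factors through a Taylor map with embeddings $\tau_1,\dots,\tau_r$. Choose an algebraically closed field $\Omega''\supset\Omega'$ and an automorphism~$\theta$ of $\Omega''$ over~$\Omega$, such that $\theta(\Omega')\cap\Omega'=\Omega$. Applying $\theta$ to the entries of~$\sigma$ gives a standard representation that involves only the embeddings~$\theta\tau_j$, and agrees with~$\sigma$ on~$\Gamma_1$. If $\tau_i(K)\not\subset\Omega$, then $\tau_i$ is inequivalent to every~$\theta\tau_j$. Factor both representations through one Taylor map over~$\Omega''$. The two resulting morphisms are equal by Lem.~\ref{dense}, so they are trivial on the factor that corresponds to any such~$\tau_i$. Thus, we may assume $\tau_i(K)\subset\Omega$ for all~$i$.

Each entry of~$\sigma$ is now an $\Omega'$-linear combination of differential polynomials over~$\Omega$. Expand the coefficients in a basis of $\Omega'$ over~$\Omega$ that contains~$1$. The components along the other basis vectors vanish on~$\Gamma_1$, so they vanish identically, by Lem.~\ref{dense}.

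\step{4}{Completion of the proof.}
Now let $S$ be arbitrary. Choose a finite subset~$S_0$ such that $\Ga$ has $S_0$-rank at least two. The preceding steps give a standard representation~$\sigma$ that agrees with~$\alpha$ on a finite-index subgroup of $\Gamma\cap\Ga(\OO(S_0))$. By Lem.~\ref{commens}, we have $\alpha=\sigma\nu$, where $\nu$ is a homomorphism that commutes with~$\sigma$. The kernel of~$\nu$ is infinite, so $\nu(\Gamma)$ is finite (see~\ref{NST}). Since $\sigma$ agrees with~$\alpha$ on a finite-index subgroup, both the uniqueness and the assertion about the Zariski closure follow from Lem.~\ref{dense}.
\end{proof}

\section{Applications} \label{appl-sect}

We now prove the three corollaries stated in the introduction.

\begin{proof}[Proof of Cor.~\ref{cohom}]
Consider Taylor maps $f\colon K\to B$ such that $q\ge2$ and $\tau_1(x)=x^{1/p^m}$ for some $m\ge0$. Use the notation $P=\Ga(B)=\prod P_i$ of \S\ref{diff-sect}, and write $P_1=L\ltimes N$. Then $P$ acts on~$V$ through the $m$th Frobenius morphism $L\to\Ga_\Omega$. By Lem.~\ref{dense}, the restriction $H^1(P,V)\to H^1(\Gamma,V)$ is injective.

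A cocycle $z\colon\Gamma\to V$ defines a block triangular representation on $V\oplus\Omega$. By the Main Theorem and Lem.~\ref{dense}, there are a Taylor map~$f$ as above and a rational cocycle $\hat z\colon P\to V$, such that $z-\hat z\circ f$ vanishes on a finite-index normal subgroup~$\Gamma_1$. This difference takes values in $V^{\Gamma_1}=0$. Hence any finite set of classes in $H^1(\Gamma,V)$ comes from a single $H^1(P,V)$, and it suffices to prove the corollary with $P$ in place of~$\Gamma$.

For $i>1$, a cocycle on~$P$ maps $P_i$ into $V^{P_1}=0$. Therefore
$$H^1(P,V)=H^1(L,V)\oplus\Hom_L(N,V),$$
where the last term consists of the $L$-equivariant morphisms of algebraic groups. The Lie algebra~$\mathfrak l$ of~$L$ is an irreducible $L$-module, so it is perfect. Hence the first Frobenius kernel of~$L$ has no nonzero homomorphism to the additive group. By induction, neither does the $m$th. So the inflation-restriction sequence gives $H^1(L,V)=H^1(\Ga_\Omega,V)$.

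Since $\mathfrak l$ is perfect, $[N,N]$ is the kernel of reduction modulo~$\epsilon^2$, and $N/[N,N]=\mathfrak l$. Separating an additive polynomial into its homogeneous parts, we find
$$\Hom_L(N,V)=\bigoplus_{i\ge0}\{\text{$L$-equivariant linear maps }\mathfrak l^{(i)}\to V\},$$
where $\mathfrak l^{(i)}$ is the $i$th Frobenius twist. These twists are irreducible and pairwise non-isomorphic. The $m$th Frobenius kernel acts trivially on~$\mathfrak l^{(i)}$ only if $i\ge m$, and then $\mathfrak l^{(i)}=\mathfrak g^{(i-m)}$. So $\Hom_L(N,V)$ has dimension~$1$ in case~(1), and is zero in case~(2).

Finally, in case~(1), the same inflation argument gives $H^1(\Ga_\Omega,V)\cong H^1(\Ga_\Omega,\mathfrak g)$. This is zero, because $\mathfrak g$ is an irreducible Weyl module, and hence an induced module \cite[II.4.13]{Ja}.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{adelic}]
(1) Apply the Main Theorem over an algebraic closure of~$k$, and factor $\sigma$ through a Taylor map~$f$. Since $K$ is finitely generated, the fields $\tau_i(K)$ and the coefficients of~$\sigma$ lie in a finite extension~$k'$ of~$k$. The residue field of~$k'$ is finite, so each $\tau_i$ induces a nontrivial absolute value on~$K$. Let $T$ be the set of corresponding places. Hasse derivatives are continuous, so $f$ extends to a continuous ring homomorphism on $\prod_{v\in T}K_v$. This gives the desired extension of~$\sigma$.

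(2) Apply (1) to the restriction to~$\Gamma$, which is bounded. Write the extension as $\pi\pi'$, where $\pi$ is a representation of~$G$ and $\pi'$ is a representation of $\prod_{v\in T\smallsetminus S}\Ga(K_v)$. Since $\pi'(\Gamma)$ is bounded, so is $\pi(\Gamma)$. By Lem.~\ref{weights}(2), $\pi$ is trivial. Thus, on a finite-index subgroup of~$\Gamma$, the given homomorphism is continuous for the congruence topology. So it is trivial on an open subgroup of the congruence kernel.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{radical}]
Torsors under vector groups over affine varieties are trivial. So $\Ua\to\Ua/\Ua^d$ has a section through~$e$, and $\Ua$ is an affine space over~$K$, with origin~$e$. By a \emph{congruence subgroup} of~$\Ua$, we mean an $S$-arithmetic subgroup that contains all points with coordinates in some nonzero ideal of~$\OO(S)$. Its image in $\Ua/\Ua^d$ is again a congruence subgroup.

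By Lems.~\ref{ring-dense} and~\ref{dense}, every $S$-arithmetic subgroup of~$\Ha$ is dense in the connected group~$\Ha(B)$, for every Taylor map. So the conclusion of the corollary passes to subrepresentations. By restricting and inducing, we may therefore assume that the given representation~$\alpha$ is defined on $\Gamma\ltimes\Delta$, where $\Delta$ is a congruence subgroup of~$\Ua$. We claim that
\begin{equation} \tag{$*$}
\text{$\alpha$ is a differential polynomial on some congruence subgroup of $\Ua$.}
\end{equation}
Together with the Main Theorem for~$\alpha|_\Gamma$, this gives a morphism on $\Ha(B)$ that agrees with~$\alpha$ on a finite-index subgroup. By density it is a homomorphism, as desired. We prove~$(*)$ by induction on~$d$.

\step{1}{The case $d=1$.}
We may assume $\Ua=V$ is absolutely irreducible. The ring $R\subset\End_K(V)$ generated by~$\Gamma$ is infinite, and spans $\End_K(V)$. So it is a prime ring that satisfies a polynomial identity, and its center is $R\cap K$. By Posner's Theorem, such a ring is finite-dimensional over its center if the center is a field \cite[\S1.7]{Ro}. Hence the center is not a finite field, so $R$ contains a scalar~$r$ that is transcendental over~$\Fp$.

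The Zariski closure~$W$ of $\alpha(\Delta)$ is commutative of exponent dividing~$p$, so $W^\circ$ is a vector group. Let $M=\Delta\cap\alpha^{-1}(W^\circ)$. Then $r$ acts on the finite group $\Delta/M$, so $M\supset h(r)\Delta$ for some nonzero polynomial~$h$ over~$\Fp$. Thus, $M$ is a congruence subgroup. The additive coordinates of~$W^\circ$ generate a finite-dimensional module under the normalizer of~$W^\circ$. Composing with~$\alpha$, we obtain a finite-dimensional, $\Gamma$-invariant space~$\Phi$ of additive maps $M\to\Omega$. Since $W^\circ$ is connected, no nonzero element of~$\Phi$ vanishes on a finite-index subgroup.

Because $r\in R$, the space~$\Phi$ is invariant under $\phi(x)\mapsto\phi(rx)$. Replacing $r$ by some $r^{p^m}$, we may assume this operator is diagonalizable. Let $\phi$ be an eigenvector, with eigenvalue~$\xi$. If $\xi$ were a root of a nonzero polynomial~$h$ over~$\Fp$, then $\phi$ would vanish on the finite-index subgroup $h(r)M$. So $r\mapsto\xi$ defines an embedding $\Fp(r)\to\Omega$, and $\phi$ extends to an $\Omega$-linear functional on $V(K)\otimes_{\Fp(r)}\Omega$. Decompose this space according to the local factors of the finite-dimensional algebra $K\otimes_{\Fp(r)}\Omega$. If $q$ is a large power of~$p$, then on each summand the elements $x^q$, for $x\in K$, act as the scalars $\tau(x)^q$, for some embedding~$\tau$. So $\phi$ is a differential polynomial, by Lem.~\ref{semilinear}. This proves~$(*)$ for $d=1$.

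\step{2}{If $d>1$, then $\alpha$ is a differential polynomial on a congruence subgroup of $V=\Ua^d$.}
Let $W$ and~$Z$ be the Zariski closures of $\alpha(\Delta)$ and $\alpha(\Delta\cap V)$. Then $Z$ is central in~$W$ and normalized by~$\alpha(\Gamma)$. By induction, $\alpha$ modulo~$Z$ is a differential polynomial on a congruence subgroup~$\Delta'$ of~$\Ua/V$. The commutator is a morphism $W/Z\times W/Z\to W$, so $\alpha([x,y])$ is a differential polynomial in $x,y\in\Delta'$. Choose $x_1,\dots,x_l\in\Delta'$ whose images span~$V_1$. By hypothesis, there are linear maps $y_i\colon V\to V_{d-1}$ with $v=\sum_i[x_i,y_i(v)]$. On a congruence subgroup of~$V$, every $y_i(v)$ belongs to~$\Delta'$, and $\alpha(v)=\prod_i\alpha([x_i,y_i(v)])$.

\step{3}{Completion of the proof.}
Shrinking $\Gamma$ and~$\Delta$, we may assume $\alpha=\phi\circ f$ on $\Delta\cap V$, where $f\colon K\to B$ is a Taylor map and $\phi$ is a morphism on~$V(B)$. Consider
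$$\alpha'=(f,\alpha)\colon\Gamma\ltimes\Delta\to\Ha(B)\times\GL_n(\Omega).$$
The Zariski closure~$Z'$ of $\alpha'(\Delta\cap V)$ lies in the graph of~$\phi$. By induction, there are a congruence subgroup~$\Delta_1$ and a Taylor map $f'\colon K\to B'$ dominating~$f$, such that, on~$\Delta_1$, the map $\alpha'$ modulo~$Z'$ is the composite of~$f'$ with a morphism on~$\Ua(B')$.

Let $Q$ be the Zariski closure of $(f',\alpha)(\Delta_1)$. If $(e,w)\in Q$, then the preceding factorization shows that $(e,w)\in Z'$, so $w=e$. Hence the projection $Q\to\Ua(B')$ is bijective, so it is a purely inseparable isogeny. Therefore, for some~$m$, the $p^m$th power of each entry of $\alpha|_{\Delta_1}$ is a differential polynomial. The $p$th root of a differential polynomial is a differential polynomial, so $(*)$ follows.
\end{proof}

\section{Auxiliary facts} \label{aux-sect}

This section contains the algebraic lemmas and the published theorems used above. None of it depends on the preceding three sections.

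\subsection{Differential polynomials} \label{diff-sect}

Let $F$ be $K$ or~$K_v$, and let $q$ be a power of~$p$. Then $1,t,\dots,t^{q-1}$ is a basis of $F$ over~$F^q$. For $j<q$, the map~$D_j$ is $K^q$-linear, so it extends to a continuous, $K_v^q$-linear map on~$K_v$. Thus, differential polynomials are defined over~$F$. (The embeddings~$\tau$ need not be continuous.) By the Leibniz rule, restricting one from $X(K_v)$ to $X(K)$ gives another.

\begin{defn} \label{taylor}
Two embeddings $F\to\Omega$ are \emph{equivalent} if they differ by an integral power of the Frobenius automorphism~$\Fr$ of~$\Omega$. Given pairwise inequivalent embeddings $\tau_1,\dots,\tau_r$ and a power~$q$ of~$p$, the associated \emph{Taylor map} is the ring homomorphism
$$f\colon F\to B=\bigl(\Omega[\epsilon]/(\epsilon^q)\bigr)^r,\qquad f(x)=\Bigl(\sum_{j<q}\tau_i(D_jx)\,\epsilon^j\Bigr)_{i=1}^r.$$
For a smooth affine $F$-variety~$X$, we regard $X(B)$ as an $\Omega$-variety by restriction of scalars, and also write $f$ for the map $X(F)\to X(B)$.
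\end{defn}

Any two Taylor maps are \emph{dominated} by a third, in the sense that they are obtained from it by omitting factors, truncating, and applying nonnegative powers of~$\Fr$ to the coefficients. Hence the differential polynomials are exactly the functions $\phi\circ f$, where $f$ is a Taylor map and $\phi$ is regular on~$X(B)$. One Taylor map serves for any finite set of them.

\begin{lem} \label{semilinear}
For each embedding~$\tau$, the maps $\tau D_j$, for $j<q$, form a basis of the space of additive maps $\phi\colon F\to\Omega$ that satisfy $\phi(s^qx)=\tau(s)^q\phi(x)$ for all $s,x\in F$. As $\tau$ varies, these spaces are linearly independent.
\end{lem}

\begin{proof}
The space has dimension~$q$, and the matrix $(D_jt^i)_{i,j<q}$ is unitriangular. Different embeddings give eigenspaces for different characters of~$F^\times$.
\end{proof}

\begin{lem} \label{ring-dense}
For every Taylor map, $f(F)$ is Zariski dense in~$B$. If $F=K$ and $S$ is finite, then so is $f(I)$, for every nonzero ideal~$I$ of~$\OO(S)$.
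\end{lem}

\begin{proof}
A proper closed subgroup of the vector group~$B$ is annihilated by a nonzero additive polynomial. The composite of such a polynomial with~$f$ is a nontrivial linear combination of the maps $\Fr^m\tau_iD_j$, so it is nonzero by Lem.~\ref{semilinear}.

Let $J$ be the identity component of the closure of~$f(I)$. For $x\in K^\times$, the group $xI$ is commensurable with~$I$, so $f(x)J=J$. Since $J$ contains $f(y)$ for some $y\ne0$, it contains~$f(K)$.
\end{proof}

Now let $f\colon K\to B$ be a Taylor map, and write $P=\Ga(B)=P_1\times\dots\times P_r$. The group~$\Ga$ splits over each factor $\Omega[\epsilon]/(\epsilon^q)$ of~$B$. So $P_i=L_i\ltimes N_i$, where $L_i$ is the base change of~$\Ga$ by~$\tau_i$, and $N_i$ is the unipotent kernel of reduction modulo~$\epsilon$. Also, $P_i$ is generated by root elements, so it is connected and perfect.

\begin{lem} \label{dense}
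If $\Lambda$ is a subgroup of\/ $\Ga(K)$ that contains an infinite $S_0$-arithmetic subgroup, for some finite set~$S_0$, then $f(\Lambda)$ is Zariski dense in~$P$.
\end{lem}

\begin{proof}
A closed normal subgroup of~$P$ with infinite image in every~$L_i$ is all of~$P$. Indeed, it maps onto $\prod L_i$, so the quotient by it is both unipotent and perfect. The same applies to each~$P_i$.

Let $Q$ be the Zariski closure of $f(\Ga(K))$. Since $K\otimes_{K^q,\tau_i}\Omega\cong\Omega[\epsilon]/(\epsilon^q)$, the group~$P_i$ is a base change of the Weil restriction $R_{K/K^q}\Ga$. A perfect, smooth, connected affine group is unirational \cite[Prop.~A.2.11]{CGP}, so the $K^q$-points of this Weil restriction are dense. That is, $Q$ projects onto~$P_i$. Hence $Q\cap P_i$ is normal in~$P_i$.

Let $\Ta$ be a maximal $K$-torus of~$\Ga$, split by a finite separable extension~$K'$, and let $\Ta'=R_{K'/K}(\Ta_{K'})$. This is an open subset of an affine space, so $f(\Ta'(K))$ is dense in $\Ta'(B)$ by Lem.~\ref{ring-dense}. The norm $\Ta'\to\Ta$ is smooth and surjective, so it is surjective on $B$-points. Hence $Q\supset\Ta(B)$. Therefore $Q\cap P_i$ has infinite image in~$L_i$, so it equals~$P_i$. Thus, $Q=P$.

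We may assume $\Lambda$ is $S_0$-arithmetic, so it is commensurated by $\Ga(K)$. Then the identity component of the closure of $f(\Lambda)$ is normal in $Q=P$. It has infinite image in each~$L_i$, so it is~$P$.
\end{proof}

\subsection{$S$-arithmetic groups} \label{arith-sect}

\begin{thm}[{Margulis \cite[Thm.~VIII.2.6]{Ma}}] \label{NST}
Every infinite normal subgroup of\/~$\Gamma$ has finite index. In particular, every finite-index subgroup of\/~$\Gamma$ has finite abelianization. \qed
\end{thm}

\begin{thm} \label{lattice}
Assume $S$ is finite.
\begin{enumerate}
\item Each factor~$G_v$ of~$G$ is generated by the unipotent radicals of two opposite minimal parabolic subgroups, and every proper normal subgroup of~$G_v$ is central \textnormal{\cite[\S\S I.1.5, I.2.3]{Ma}}.
\item $\Gamma$ is a finitely generated, irreducible lattice in~$G$ \textnormal{(\cite[\S I.3.2]{Ma}, \cite{Be})}.
\item Every element of~$G$ that generates an unbounded subgroup acts ergodically on $G/\Gamma$ \textnormal{\cite[\S II.7]{Ma}}.
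\item There is a Borel fundamental domain~$\Fund$ for $G/\Gamma$ with the following property. For each $g\in G$, the word length of the element $\gamma\in\Gamma$ with $gx\in\Fund\gamma$ is an integrable function of $x\in\Fund$. \qed
\end{enumerate}
\end{thm}

Assertion~(4) is immediate for cocompact lattices. In general, it follows from \cite[Prop.~VIII.1.2]{Ma} and the theorem of Lubotzky, Mozes and Raghunathan~\cite{LMR}; see \cite[\S2]{Sh}.

\subsection{Lifting an action by inner automorphisms}

\begin{thm}[{Prasad--Raghunathan \cite{PR}, Prasad \cite{Pr}}] \label{PR}
If\/ $\Ga$ is isotropic over~$K_v$, then $G_v$ has a universal topological central extension~$\widetilde G_v$. It is perfect, and its kernel is the finite group of roots of unity of~$K_v$. In particular, the order of the kernel is prime to~$p$. \qed
\end{thm}

\begin{thm}[{Borel--Tits \cite[Thm.~A]{BT}}] \label{BT}
If\/ $\Ga$ is isotropic over~$K_v$, then every homomorphism with Zariski dense image from~$G_v$ to an adjoint simple group over\/~$\Omega$ is induced by a field embedding $K_v\to\Omega$, followed by an isogeny. \qed
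\end{thm}

\begin{lem} \label{lift}
Assume $S$ is finite. Let $\Alg$ be a finite-dimensional algebra with~$1$ over a local field~$k$ of characteristic~$p$, and suppose $G$ acts continuously on~$\Alg$ by inner automorphisms. Then there is a continuous homomorphism $\pi\colon G\to\Alg^\times$ with $g\cdot s=\pi(g)s\pi(g)^{-1}$ for all $g\in G$ and $s\in\Alg$.
\end{lem}

\begin{proof}
For each factor~$G_v$, the closed subgroup
$$\{\,(g,x)\in G_v\times\Alg^\times\mid g\cdot s=xsx^{-1}\text{ for all }s\in\Alg\,\}$$
is a second countable, locally compact central extension of~$G_v$. So Thm.~\ref{PR} gives a continuous homomorphism $\pi_v\colon\widetilde G_v\to\Alg^\times$ that induces the action. We claim that $\pi_v$ is trivial on the kernel~$Z$ of $\widetilde G_v\to G_v$. The order of~$Z$ is prime to~$p$, so it suffices to show that $Z$ acts trivially in every finite-dimensional irreducible representation~$\psi$ of~$\widetilde G_v$ over an algebraic closure of~$k$.

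The group~$\widetilde G_v$ is perfect and has no proper subgroup of finite index. So the Zariski closure~$H$ of the image of~$\psi$ is connected and semisimple. Apply Thm.~\ref{BT} to the homomorphism from~$G_v$ to each simple factor of the adjoint group of~$H$. Since $\Ga$ is simply connected, the resulting isogenies lift to the simply connected covers of these factors \cite[Prop.~2.24]{BT2}. The product of these covers maps onto~$H$, so we obtain a homomorphism $\psi'\colon G_v\to H$ that agrees with~$\psi$ modulo the center of~$H$. Since $\widetilde G_v$ is perfect, $\psi$ is the pullback of~$\psi'$. This proves the claim.

Thus, $\pi_v$ is a continuous homomorphism on~$G_v$. For $w\ne v$ and $h\in G_w$, the map $g\mapsto[\pi_v(g),\pi_w(h)]$ takes values in the center of~$\Alg$. So it is a homomorphism from~$G_v$ to an abelian group, and is therefore trivial. Hence we may take $\pi=\prod_v\pi_v$.
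\end{proof}

\end{document}
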